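\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newfont{\cyr}{wncyr10 scaled 1100}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathscr L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\f}{\boldsymbol f}
\newcommand{\Sha}{\mbox{\cyr{X}}}
\newcommand{\BK}{\mathrm{BK}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Sel}{Sel}
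\DeclareMathOperator{\Symb}{Symb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Shafarevich--Tate groups in Coleman families]{On Shafarevich--Tate groups and analytic ranks\\in Coleman families through forms of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight, level $N\geq5$ and trivial character, and let $\f$ be a Coleman family of positive slope through $f$ at a prime $p\nmid2N$. With no assumption on the rank of $f$ or on its residual representation, we determine the asymptotic structure of the $p$-primary Shafarevich--Tate groups of the specializations of $\f$ near $f$. These groups are finite, and their Bloch--Kato quotients have exactly as many unbounded cyclic factors as the Selmer rank of $f$ exceeds the minimum allowed by the root number. The main step is to show that all but finitely many classical specializations of $\f$ have minimal algebraic rank and, when the root number is $+1$, non-zero central value, as conjectured by Greenberg.
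\end{abstract}

\maketitle

\section{Introduction}

This article studies ranks and Shafarevich--Tate groups of modular forms in a $p$-adic family passing through a form of arbitrary rank. All our newforms have even weight and trivial character. If $g$ is a newform of weight $k$, then we write $\varepsilon(g)$ for its root number and set $r_{\min}(g):=(1-\varepsilon(g))/2$. Let $V_g$ be the self-dual $p$-adic representation of $g$ and let $\Sel(g)$ be the Bloch--Kato Selmer group over $\Q$ of $V_g/T_g$, where $T_g$ is a Galois-stable lattice. We consider the following invariants:
\begin{itemize}
\item the \emph{analytic rank} $r_\an(g):=\mathrm{ord}_{s=k/2}L(g,s)$;
\item the \emph{Selmer rank} $r_{\Sel}(g):=\dim H^1_f(\Q,V_g)$;
\item the \emph{algebraic rank} $r_\alg(g)$, which is the dimension of the subspace of $H^1_f(\Q,V_g)$ spanned by Abel--Jacobi images of cycles defined over $\Q$;
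\item Nekov\'a\v{r}'s \emph{Shafarevich--Tate group} $\Sha(g)$, which is the quotient of $\Sel(g)$ by the divisible subgroup coming from cycles, and its Bloch--Kato quotient $\Sha_\BK(g):=\Sel(g)/\Sel(g)_{\mathrm{div}}$.
\end{itemize}
Thus $\Sha(g)$ is finite if and only if $r_\alg(g)=r_{\Sel}(g)$, and $\Sha(g)=\Sha_\BK(g)$ if $r_{\Sel}(g)=0$.

Let $f$ be a newform of weight $k_0$ and level $N\geq5$, and let $p\nmid2N$ be a prime. Fix a $p$-stabilization of $f$ that has \emph{positive slope} and is \emph{noble}. The latter condition means that the Hecke polynomial at $p$ has distinct roots and that, if the slope is $k_0-1$, the representation $V_f$ is not split at $p$. A unique Coleman family $\f$, defined over a disc $U$ in weight space, passes through this stabilization (\cite[Theorem 4.6.4]{LZ}). We call an integer $k\in U$ \emph{classical} if the specialization of $\f$ at $k$ is a $p$-stabilization of a newform $f_k$ of level $N$. We write $\cO$ for the valuation ring of the coefficient field $L$ of $\f$.

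Pati, Ponsinet and Vigni (\cite{PPV}) studied these invariants when $k_0=2$, the level is square-free, $p$ is large and $f$ has rank at most $1$. Their method propagates a non-torsion Heegner point along $\f$, and there is no such point in higher rank. Our first result describes what happens in general.

\begin{theoremA}
The integer $r_{\Sel}(f)-r_{\min}(f)$ is even and non-negative, say equal to $2s$. There are integers $e_1,\dots,e_s\geq1$ with the following property. For all classical $k\neq k_0$ that are congruent to $k_0$ modulo $2(p-1)$ and $p$-adically close enough to $k_0$, the group $\Sha(f_k)$ is finite and there is a homomorphism
\[ \Sha_\BK(f_k)\longrightarrow\bigoplus_{i=1}^s\Bigl(\cO\big/(k-k_0)^{e_i}\cO\Bigr)^{\!2} \]
whose kernel and cokernel have order bounded independently of $k$. In particular, $\#\Sha_\BK(f_k)$ stays bounded as $k\to k_0$ if $r_{\Sel}(f)\leq1$, and it tends to infinity otherwise.
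\end{theoremA}

So the Selmer rank of $f$ can be read off from its root number and from the finite groups attached to its neighbours. As an application, for every odd prime $p\neq389$ the $p$-primary Shafarevich--Tate groups of the newforms of level $389$ and analytic rank $0$ are unbounded (Corollary \ref{elliptic-coro}).

To prove Theorem A one must know the generic rank along $\f$. Greenberg (\cite{Greenberg}) conjectured that $r_\an(f_k)=r_{\min}(f_k)$ for all but finitely many $k$, and the same statement for algebraic ranks is conjectured in \cite[\S4.2]{PPV}.

\begin{theoremB}
For all but finitely many classical $k\in U$ the following hold:
\begin{enumerate}
\item if $\varepsilon(f_k)=+1$, then $L(f_k,k/2)\neq0$;
\item $r_\alg(f_k)=r_{\Sel}(f_k)=r_{\min}(f_k)$, so $\Sha(f_k)$ is finite.
\end{enumerate}
\end{theoremB}

This rests on a statement about all the newforms of a given level.

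\begin{theoremC}
For every $M\geq1$, the number of newforms $g$ of weight $k$ and level dividing $M$ such that $\varepsilon(g)=+1$ and $L(g,k/2)=0$ is bounded independently of $k$.
\end{theoremC}

We do not prove all of Greenberg's conjecture. When $\varepsilon(f_k)=-1$ we show that a Heegner cycle is non-torsion, but passing from this to $r_\an(f_k)=1$ still needs the non-degeneracy of heights that is assumed in \cite{PPV}. Moreover, we do not treat families of slope $0$, and Theorem C does not give finiteness over all weights.

Earlier results on ranks in families, such as those of \cite{PPV} and \cite{Vigni}, start from a specialization of minimal rank. Selmer groups in families were studied by Nekov\'a\v{r}--Plater (\cite{NP}), Bella\"iche (\cite{Bellaiche}) and Pottharst (\cite{Pottharst}), and our deduction of Theorem A from Theorem B uses their methods. For Shafarevich--Tate groups in Hida families, see \cite{DLVZ}. As for Theorem C, analytic methods give a positive proportion of non-zero central values (\cite{IS}, \cite{BF}). Recently Jin (\cite{Jin}) proved, using forms of half-integral weight modulo $2$, that there are no exceptions in level $1$. Xue (\cite{Xue}) then obtained the bound $O(\sqrt k)$ for each quadratic twist of the forms of level $1$.

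Here is our strategy. We evaluate a universal $p$-adic modular function at Heegner points and obtain an ideal $I$ of a big Hecke algebra, in the spirit of Bertolini--Darmon--Prasanna (\cite{BDP}) and Kriz--Li (\cite{KL}). In weight $2$, an argument of Gross--Kohnen--Zagier (\cite{GKZ}) relates the generators of $I$ to modular symbols. Congruences carry this relation to all weights, and it shows that $I$ vanishes at every form counted in Theorem C. The theory of the Iwasawa algebra of $\PGL_2(\Z_p)$ then allows us to pass from level $N$ to level $Np^n$. We add one prime at a time to the level, a change of primes that is reminiscent of \cite{KW}. Finally, a component of the eigencurve of positive slope has unboundedly many classical points of a given weight, so $I$ cannot vanish on it.

\subsection{Notation and conventions}

We fix embeddings of $\bar\Q$ into $\C$ and into $\bar\Q_p$. If $D$ is $1$ or a fundamental discriminant, then $\chi_D$ is its Kronecker character. If an ideal $\fa$ acts on a module $X$, then $X[\fa]$ is the submodule killed by $\fa$. In Sections \ref{symbols-sec}--\ref{level-sec} the prime $p$ is arbitrary and $N\geq1$ is any integer prime to $p$.

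\section{Modular symbols and Iwasawa algebras} \label{symbols-sec}

In this section we count the newforms at which an ideal of the big Hecke algebra vanishes.

\subsection{The Iwasawa algebra and polynomials}

Set $G:=\PGL_2(\Z_p)$ and let $G_n$ be the kernel of reduction modulo $p^n$. Put $\Lambda:=\Z_p[[G]]$ and $\Lambda_n:=\Z_p[[G_n]]$. For $n\geq2$ the group $G_n$ is uniform, so $\Lambda_n$ is a noetherian domain. For $\gamma=\bigl(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\bigr)\in G$ set
\[ x\cdot\gamma:=\frac{ax+c}{bx+d},\qquad j(\gamma,x):=\frac{(bx+d)^2}{\det\gamma}. \]
The space $\mathscr V_m$ of polynomials of degree at most $2m$ over $\Q_p$ is a left $\Lambda$-module via $(\gamma P)(x):=j(\gamma,x)^mP(x\cdot\gamma)$.

Let $F/\Q_p$ be unramified of degree $5$ and let $\Omega$ be the set of $x\in\cO_F$ whose reduction is not in $\F_p$. Then $j(\gamma,x)\in\cO_F^\times$ for $x\in\Omega$. The group $G$ acts freely on $\Omega$, because the fixed points of a non-trivial M\"obius transformation have degree at most $2$. There are infinitely many orbits, as $\dim\Omega>\dim G$.

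\begin{lemma} \label{independence-lemma}
Let $\mu\in\Lambda$ be non-zero, let $\kappa\in\hat\Z$ and let $x_1,\dots,x_R\in\Omega$ lie in distinct orbits. The linear forms
\[ \ell_{i,\kappa}(P):=\int_Gj(\gamma,x_i)^\kappa P(x_i\cdot\gamma)\,d\mu(\gamma) \]
on $F[x]$ are linearly independent.
\end{lemma}

\begin{proof} Each orbit is homeomorphic to $G$, so the $\ell_{i,\kappa}$ are given by non-zero measures on $\Omega$ with disjoint supports. Polynomials are dense among the continuous functions $\Omega\to F$, by the $p$-adic Stone--Weierstrass theorem. \end{proof}

Part (2) of the next result is the one-variable case of a bound of Fu (\cite{Fu}), which builds on \cite{AW}. We give a direct proof that is valid for all $p$.

\begin{proposition} \label{polynomials-prop}
Let $\mu\in\Lambda$ be non-zero.
\begin{enumerate}
\item The rank of $\mu$ on $\mathscr V_m$ is unbounded as $m$ varies over the integers of either parity.
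\item If $\mu\in\Lambda_2$, then the kernel of $\mu$ on $\mathscr V_m$ has dimension bounded independently of $m$.
\end{enumerate}
\end{proposition}

\begin{proof} (1) Fix $R\geq1$ and $\kappa\in\{0,1\}$. By Lemma \ref{independence-lemma}, there are $P_1,\dots,P_R\in F[x]$ with $\det\bigl(\ell_{i,\kappa}(P_{i'})\bigr)\neq0$. This remains true if we replace $\kappa$ with a large integer $m$ close to $\kappa$ in $\hat\Z$. Since $\ell_{i,m}(P)=(\mu P)(x_i)$ on $\mathscr V_m\otimes F$, the rank of $\mu$ on $\mathscr V_m$ is at least $R$.

(2) For $\gamma\in G_2$, both $j(\gamma,x)-1$ and $x\cdot\gamma-x$ lie in $p^2\Z_p\langle x\rangle$. For $\kappa\in\Z_p$ we may therefore set
\[ c_i(\kappa):=\int_{G_2}j(\gamma,x)^\kappa\,\frac{(x\cdot\gamma-x)^i}{i!}\,d\mu(\gamma)\in p^i\Z_p\langle x\rangle,\qquad D_\kappa:=\sum_{i\geq0}c_i(\kappa)\partial^i, \]
where $\partial:=d/dx$. By Taylor's formula, $D_m$ acts on $\mathscr V_m$ as $\mu$. By Lemma \ref{independence-lemma}, no $D_\kappa$ is zero. Let $d(\kappa)$ be the largest $i$ for which the Gauss norm of $c_i(\kappa)$ is maximal. The $c_i$ are continuous in $\kappa$, uniformly in $i$. Hence $d(\kappa)$ is locally constant on $\Z_p$, and so it is bounded. It suffices to show that the kernel of $D_m$ on $\Q_p[x]$ has dimension at most $d:=d(m)$.

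Suppose that $P_0,\dots,P_d$ are linearly independent elements of this kernel. Let $A$ be the localization of $\Z_p\langle x\rangle$ at $(p)$, which is a discrete valuation ring stable under $\partial$. Put $w_i:=(\partial^iP_0,\dots,\partial^iP_d)$. Let $X$ be the $A$-span of all the $w_i$ and let $X'$ be the $A$-span of $w_0,\dots,w_{d-1}$. Then $X$ is finitely generated, and it has rank $d+1$ because the Wronskian of $P_0,\dots,P_d$ is not zero. Dividing $\sum_ic_i(m)w_i=0$ by $c_d(m)$ gives $w_d\in X'+pX$. Thus $X'+pX$ contains $w_0$ and is stable under $\partial$, so it equals $X$. By Nakayama's lemma $X=X'$, which has rank at most $d$. This is a contradiction. \end{proof}

\subsection{The big Hecke algebra} \label{hecke-subsec}

Let $\Delta$ be the group of divisors of degree $0$ on $\mathbb P^1(\Q)$. For $M\,|\,N$ let $\Gamma_M\subset G$ be the image of $\Gamma_0(M)$ and set $\M_M:=\Lambda\otimes_{\Z[\Gamma_M]}\Delta$. This is a finitely generated $\Lambda$-module and a quotient of $\M_N$. For a left $\Lambda$-module $X$, the modular symbols with values in $X$ are
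\[ \Symb_M(X):=\Hom_{\Gamma_M}(\Delta,X)=\Hom_\Lambda(\M_M,X). \]
Integral matrices of determinant prime to $p$ lie in $G$. Hence the operators $T_n$ with $(n,Np)=1$ act on $\M_M$ by $\mu\otimes\delta\mapsto\sum_i\mu\alpha_i^{-1}\otimes\alpha_i\delta$, where the $\alpha_i$ are the usual coset representatives. The Fricke involution $W_M$ acts in the same way. Let $\T$ be the closure of the $\Z_p$-algebra generated by the $T_n$ in the compact ring $\End_\Lambda(\M_N)$. It acts on all the modules $\Symb_M(X)$.

The kernel of $\Symb_M(X)\to H^1(\Gamma_M,X)$ consists of the \emph{boundary symbols}, which are those that extend equivariantly to all divisors. We use the following facts from Eichler--Shimura theory.
\begin{itemize}
\item A newform $g$ of weight $k=2m+2$ and level dividing $Mp^r$ occurs in the space $\Symb_M\bigl(\mathscr V_m\otimes\bar\Q_p[G/G_r]\bigr)$. It gives a continuous homomorphism $\lambda_g:\T\to\bar\Q_p$ such that $\lambda_g(T_n)=n^{-m}a_n(g)$.
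\item The boundary symbols in $\Symb_M(\mathscr V_m)$ have dimension at most the number of cusps. After extending scalars, the quotient is the sum of two copies of $S_k(\Gamma_0(M))$, compatibly with $W_M$.
\item For $r\geq2$, the space $\Symb_N\bigl(\Q_p[G/G_r]\bigr)$ is the compactly supported $H^1$ of a modular curve for $\PGL_2$. The action of $\T$ on it is semisimple. Its characters come from newforms and Eisenstein series of weight $2$, trivial character and level dividing $Np^\infty$, and only newforms occur modulo boundary symbols.
\end{itemize}
Let $\T_r$ be the quotient of $\T$ that acts faithfully on this last space. Since $\Gamma_N\cap G_r$ has no torsion, the $G_r$-coinvariants of $\M_N$ are free over $\Z_p$. It follows that $\T=\varprojlim\T_r$.

\subsection{Large ideals}

We say that an ideal $\fa\subset\T$ is \emph{large at level $M$} if $\Symb_M(\Lambda)[\fa]=0$, and that it is \emph{large} if this holds for $M=N$. Let $Z_k(\fa,Mp^r)$ be the set of newforms $g$ of weight $k$ and level dividing $Mp^r$ such that $\lambda_g(\fa)=0$.

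\begin{proposition} \label{large-prop}
Let $\fa$ be an ideal of $\T$.
\begin{enumerate}
\item If $\fa$ is large at level $M$, then $\#Z_k(\fa,Mp^r)$ is bounded in $k$ for every $r$.
\item If $Z_2(\fa,Np^r)$ is empty for every $r$, then $\fa$ is large.
\item If $\fa$ is not large, then the number of $g\in Z_k(\fa,N)$ with $\varepsilon(g)=+1$ is unbounded in $k$.
\end{enumerate}
\end{proposition}

\begin{proof} (1) We may assume that $r\geq2$. Put $X:=\M_M/\fa\M_M$. Then
\[ \Hom_{\Lambda_r}(X,\Lambda_r)\simeq\Hom_\Lambda(X,\Lambda)=0. \]
As $\Lambda_r$ is a noetherian domain, $X$ is generated over $\Lambda_r$ by finitely many elements, killed respectively by non-zero elements $\mu_1,\dots,\mu_t\in\Lambda_r$. For any $\Lambda$-module $Y$, the group $\Symb_M(Y)[\fa]=\Hom_\Lambda(X,Y)$ thus embeds into the direct sum of the kernels of the $\mu_i$ on $Y$. Take $Y=\mathscr V_m\otimes\Q_p[G/G_r]$, which is a sum of $[G:G_r]$ copies of $\mathscr V_m$ over $\Lambda_r$, and apply Proposition \ref{polynomials-prop}, (2).

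(2) Let $\Phi\in\Symb_N(\Lambda)[\fa]$ and $a,b\in\mathbb P^1(\Q)$. Choose non-trivial $u_a,u_b\in\Gamma_N\cap G_2$ fixing $a$ and $b$, respectively. The image of $\Phi$ in $\Symb_N\bigl(\Q_p[G/G_r]\bigr)$ is a boundary symbol, by hypothesis. So the image of $\Phi(\{a\}-\{b\})$ in $\Q_p[G/G_r]$ is the sum of a vector fixed by $u_a$ and a vector fixed by $u_b$. By the Ore condition, there is a non-zero $\mu\in\Lambda_2(u_a-1)\cap\Lambda_2(u_b-1)$. Letting $r$ vary, we get $\mu\,\Phi(\{a\}-\{b\})=0$. Since $\Lambda$ is free over $\Lambda_2$, this gives $\Phi=0$.

(3) Let $M$ be the smallest divisor of $N$ at which $\fa$ is not large. Choose a non-zero $\Phi\in\Symb_M(\Lambda)[\fa]$ with $W_M\Phi=w\Phi$, where $w=\pm1$. For $P\in\mathscr V_m$, the symbol $\delta\mapsto\Phi(\delta)P$ lies in the $w$-eigenspace of $\Symb_M(\mathscr V_m)[\fa]$. By Proposition \ref{polynomials-prop}, (1), this eigenspace has unbounded dimension as $m$ varies subject to $(-1)^{m+1}w=1$. Boundary symbols contribute a bounded dimension. So do the newforms of level smaller than $M$, by part (1). Each remaining newform contributes dimension $2$, has level $M$ and has root number $(-1)^{k/2}w=+1$. \end{proof}

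\section{Heegner points and central values}

We attach elements of $\T$ to Heegner points and compare them with central values, first in weight $2$ and then in all weights.

\subsection{The elements $\cL(d,e)$}

A pair $(d,e)$ is \emph{admissible} if $d>0>e$ are coprime fundamental discriminants, with $d=1$ allowed, and $\chi_d(\ell)=\chi_e(\ell)=1$ for all primes $\ell\,|\,2Np$. If $g$ has level dividing $Np^\infty$, then $\varepsilon(g\otimes\chi_d)=\varepsilon(g)=-\varepsilon(g\otimes\chi_e)$.

\begin{theorem}[Bump--Friedberg--Hoffstein] \label{BFH-thm}
Let $g$ be a newform and let $S$ be a finite set of primes containing those dividing its level. There are quadratic fields, of discriminants $D$ and $D'$, in which all primes of $S$ split and such that $\varepsilon(g)D>0>\varepsilon(g)D'$, $r_\an(g\otimes\chi_D)=0$ and $r_\an(g\otimes\chi_{D'})=1$.
\end{theorem}

\begin{proof} See \cite[p. 543]{BFH}. \end{proof}

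Let $\mathcal R$ be the ring of functions on the ordinary locus, cusps included, of the $p$-adic completion of $X_0(N^3)$ over $\Z_p$. It is the ring of $p$-adic modular forms of weight $0$, and $\mathcal R/p\mathcal R$ embeds into $\F_p[[q]]$ (\cite{Katz}, \cite{Serre-padic}). We claim that
\[ \mathbf F:=\sum_{(n,Np)=1}n^{-1}T_nq^n \]
belongs to $\mathcal R\hat\otimes\T$. Indeed, let $\phi:\T_r\to\Z_p$ be linear. By \S\ref{hecke-subsec}, the series $\sum_{(n,Np)=1}\phi(T_n)q^n$ is a classical form of weight $2$, trivial character and level dividing $N^3p^\infty$. So it is a $p$-adic modular form of weight $2$. With $\theta:=q\,d/dq$, its images under $\theta^{(p-1)p^i-1}$ converge to $\phi(\mathbf F)$, which therefore has weight $0$. The claim follows since $\T_r$ is free over $\Z_p$.

Let $(d,e)$ be admissible and put $K:=\Q(\sqrt{de})$. Let $H$ be the Hilbert class field of $K$ and let $\chi$ be the genus character of $\Gal(H/K)$ attached to the factorization $de$. It is trivial on the primes above $Np$. Choose a Heegner point $x\in X_0(N^3)(H)$ of conductor $1$. It has ordinary reduction, as $p$ splits in $K$. Define
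\[ \cL(d,e):=\sum_{\sigma\in\Gal(H/K)}\chi(\sigma)\mathbf F(x^\sigma). \]
This sum is fixed by the Frobenius at $p$, so it lies in $\T$. Let $J\subset\T$ be the ideal generated by all the $\cL(d,e)$, and let $I\subset J$ be the ideal generated by the $\cL(1,e)$.

\subsection{Weight two}

Let $h$ be a newform of weight $2$ and level $M$ dividing $Np^\infty$, with Hecke field $\Q_h\subset\mathbb R$ and differential $\omega_h$. The canonical subgroup lifts $x$ to a Heegner point on $X_0(N^3p^r)$ for every $r$. For large $r$, let $x_M$ be the image of this lift in $X_0(M)$. Write $y_{d,e}\in J_0(M)(H)\otimes\Q_h$ for the $h$-component of $\sum_\sigma\chi(\sigma)(x_M^\sigma-\infty)$. The next lemma is a form of the formula of \cite{BDP}; compare \cite{KL}.

\begin{lemma} \label{log-lemma}
One has $\lambda_h\bigl(\cL(d,e)\bigr)=E_h\log_{\omega_h}(y_{d,e})$, where $E_h:=\prod_{\ell|Np}L_\ell(h,1)^{-1}\neq0$.
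\end{lemma}

\begin{proof} For large $r$, the form $\sum_{(n,Np)=1}a_n(h)q^n$ defines a differential $\omega$ on $X_0(N^3p^r)$. Let $s$ be the canonical subgroup section over the ordinary locus and put $F_h:=\lambda_h(\mathbf F)$, so that $s^*\omega=dF_h$. On an open disc an abelian integral is a primitive power series (\cite[\S3]{KRZB}). Hence
\[ u(z):=\log_\omega\bigl(s(z)-\infty\bigr)-F_h(z) \]
is constant on each ordinary residue disc. The correspondence $U_p$ sends $\infty$ to $p\cdot\infty$. It sends $s(z)$ to $p$ points $s(z_i)$, where all the $z_i$ lie in the residue disc that Frobenius maps to the disc of $z$. Since $U_p$ kills $\omega$ and $F_h$, we get $\sum_iu(z_i)=0$. Therefore $u=0$.

Now $\omega=\sum_cb_c\pi_c^*\omega_h$, where $\pi_c$ is the degeneracy map $z\mapsto cz$, the integers $c$ divide $(Np)^2$ and $\sum_cb_c=E_h$. The point $\pi_c(s(x))$ is the conjugate of $x_M$ under an ideal supported above $Np$, and $\chi$ is trivial on such ideals. The formula follows, and $E_h\neq0$ by the Weil bounds. \end{proof}

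Since $de\equiv1\pmod8$, the Gross--Zagier formula (\cite[Theorem I.6.3]{GZ}) reads
\begin{equation} \label{GZ-eq}
\hat h(y_{d,e})=C_h\sqrt{|de|}\cdot\frac{d}{ds}\Bigl(L(h\otimes\chi_d,s)L(h\otimes\chi_e,s)\Bigr)\Big|_{s=1}.
\end{equation}
Here $\hat h$ is the N\'eron--Tate height normalized over $\Q$, and $C_h>0$ depends only on $h$.

\begin{lemma} \label{J-lemma}
The ideal $J$ is large.
\end{lemma}

\begin{proof} Given $h$, apply Theorem \ref{BFH-thm} twice, enlarging $S$ the second time. This gives an admissible pair for which \eqref{GZ-eq} is not zero. The corresponding point on the abelian variety $A_h$ is then non-torsion. By \cite[Theorem 1.1]{BSW}, a consequence of the $p$-adic analytic subgroup theorem, if a totally real field of degree $\dim A$ acts on an abelian variety $A/\bar\Q$, then a non-torsion algebraic point has non-zero $p$-adic logarithm with respect to every eigendifferential. Thus $\lambda_h\bigl(\cL(d,e)\bigr)\neq0$, and Proposition \ref{large-prop}, (2) applies. \end{proof}

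\begin{lemma} \label{ratio-lemma}
Let $(d,e)$ be admissible.
\begin{enumerate}
\item If $L(h,1)\neq0$, then $\lambda_h\bigl(\cL(d,e)\bigr)^2=\rho\,\lambda_h\bigl(\cL(1,e)\bigr)^2$, where $\rho$ is the algebraic number $\sqrt d\,L(h\otimes\chi_d,1)/L(h,1)$.
\item If $L(h,1)=0$ and $L(h\otimes\chi_d,1)\neq0$, then $\lambda_h\bigl(\cL(1,e)\bigr)=0$.
\end{enumerate}
\end{lemma}

\begin{proof} In both cases $\varepsilon(h)=+1$, so $L(h\otimes\chi_e,1)=0$. Part (2) follows at once from \eqref{GZ-eq} and Lemma \ref{log-lemma}.

In case (1), formula \eqref{GZ-eq} gives $\hat h(y_{d,e})=\rho\,\hat h(y_{1,e})$. We may assume that $d>1$, that $\rho\neq0$ and that $y_{1,e}\neq0$. Then $h$, $h\otimes\chi_d$ and $h\otimes\chi_e$ have analytic ranks $0$, $0$ and $1$. Decompose the $h$-component of $J_0(M)\bigl(\Q(\sqrt d,\sqrt e)\bigr)\otimes\Q_h$ under the Galois group. By the theorem of Kolyvagin--Logach\"ev (\cite{KoLo}), the eigenspaces for $1$ and $\chi_d$ vanish and the one for $\chi_e$ is a line. The point $y_{d,e}$ lies in the sum of the eigenspaces for $\chi_d$ and $\chi_e$, and $y_{1,e}$ lies in the sum of those for $1$ and $\chi_e$. Hence $y_{d,e}=c\,y_{1,e}$ with $c\in\Q_h$, and $c^2=\rho$. Now apply Lemma \ref{log-lemma}. \end{proof}

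\subsection{Arbitrary weight}

\begin{proposition} \label{transfer-prop}
Let $g$ be a newform of weight $k$ and level dividing $Np^\infty$, and let $(d,e)$ be admissible. The following are equivalent:
\begin{enumerate}
\item $\lambda_g\bigl(\cL(d,e)\bigr)\neq0$ and $L(g,k/2)\neq0$;
\item $\lambda_g\bigl(\cL(1,e)\bigr)\neq0$ and $L(g\otimes\chi_d,k/2)\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof} Let $n$ be large and let $\Gamma'$ be the group of matrices in $\Gamma_0(N)$ that are diagonal modulo $p^n$. The map $z\mapsto z/p^n$ identifies its modular curve $X$ with $X_0(Np^{2n})$. The module $\mathcal H:=H_0(\Gamma',\Delta)\otimes\Z_p$ is a Hecke-equivariant quotient of $\M_N$, so $\T$ acts on it. For $D\in\{1,d\}$ put
\[ s_D:=\sum_{a\bmod D}\chi_D(a)\bigl(\{\infty\}-\{p^na/D\}\bigr)\in\mathcal H. \]
Fix a prime $\ell\nmid Np$ and set $\eta:=T_\ell-\ell-1$. We first show that
\begin{equation} \label{identity-eq}
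6\eta\bigl(\cL(d,e)^2s_1-\cL(1,e)^2s_d\bigr)=0.
\end{equation}
The boundary of $s_D$ is supported on the cusps $0$ and $\infty$ of $X_0(Np^{2n})$, which $\eta$ kills. The torsion of $\mathcal H$ comes from elliptic elements and is killed by $6$. So it is enough to check \eqref{identity-eq} in the $h$-component of $H_1(X,\bar\Q_p)$, for every weight $2$ newform $h$ of level dividing $Np^{2n}$.

The $h$-component of $H_1(X,\mathbb R)$ is detected by integration against the forms $h(cz/p^n)$, for suitable $c\,|\,Np^{2n}$. As $\chi_D(c)=1$, we have
\[ \int_{s_D}h(cz/p^n)\,dz=\frac{ip^n}{2\pi c}\sqrt D\,L(h\otimes\chi_D,1). \]
Thus the $h$-component of $\eta s_D$ is zero if $L(h\otimes\chi_D,1)=0$. If $L(h,1)\neq0$, then the $h$-component of $\eta s_d$ is $\rho$ times that of $\eta s_1$. Equality \eqref{identity-eq} now follows from Lemma \ref{ratio-lemma}.

Write $k=2m+2$. Let $\mathcal P\subset\C$ be the span, over the ring of integers of $\Q_g$, of the periods $\int_\delta g(z)z^idz$ with $\delta\in\Delta$ and $0\leq i\leq2m$. It is finitely generated, so it embeds into its completion $\hat{\mathcal P}$ at our chosen prime above $p$, and $\hat{\mathcal P}$ is torsion-free. Define
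\[ \psi:\Delta\longrightarrow\hat{\mathcal P}/p^n\hat{\mathcal P},\qquad\psi(\delta):=\int_\delta g(z)z^mdz. \]
For $\alpha=\bigl(\begin{smallmatrix}a_1&a_2\\a_3&a_4\end{smallmatrix}\bigr)$ of positive determinant put $Q_\alpha(z):=(a_4z-a_2)(a_1-a_3z)/\det\alpha$. With the slash operator normalized by $\det^{k/2}$, a change of variables gives
\[ \int_{\alpha\delta}g(z)Q_\alpha(z)^mdz=\int_\delta(g|_k\alpha)(z)z^mdz. \]
If $\alpha$ is integral, and is diagonal and invertible modulo $p^n$, then $Q_\alpha(z)\equiv z\pmod{p^n}$. This applies to the elements of $\Gamma'$ and to suitable coset representatives for the Hecke operators. Therefore $\psi$ induces a map on $\mathcal H$ satisfying $\psi(t\xi)=\lambda_g(t)\psi(\xi)$, first for Hecke operators $t$ and then, by continuity, for all $t\in\T$. Moreover,
\[ \psi(s_D)\equiv\sum_a\chi_D(a)\int_{p^na/D}^{i\infty}g(z)\Bigl(z-\frac{p^na}D\Bigr)^mdz=\frac{i^{m+1}m!}{(2\pi)^{m+1}}\sqrt D\,L(g\otimes\chi_D,k/2)=:\Pi_D. \]
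The element $\Pi_D\in\mathcal P[1/d]\subset\hat{\mathcal P}$ does not depend on $n$, and $\lambda_g(\eta)\neq0$ by Deligne's bound. Applying $\psi$ to \eqref{identity-eq} and letting $n\to\infty$, we obtain
\[ \lambda_g\bigl(\cL(d,e)\bigr)^2\,\Pi_1=\lambda_g\bigl(\cL(1,e)\bigr)^2\,\Pi_d \]
in $\hat{\mathcal P}$. The proposition follows. \end{proof}

\begin{corollary} \label{transfer-coro}
Let $g$ be a newform of weight $k$ and level dividing $Np^\infty$.
\begin{enumerate}
\item If $\varepsilon(g)=+1$ and $\lambda_g(I)\neq0$, then $L(g,k/2)\neq0$.
\item If $\lambda_g(I)=0$ and $\lambda_g(J)\neq0$, then $L(g,k/2)=0$.
\end{enumerate}
\end{corollary}

\begin{proof} For (1), choose $e$ with $\lambda_g\bigl(\cL(1,e)\bigr)\neq0$. Theorem \ref{BFH-thm} provides $d$ such that $(d,e)$ is admissible and $L(g\otimes\chi_d,k/2)\neq0$, and Proposition \ref{transfer-prop} applies. Part (2) is immediate from the same proposition. \end{proof}

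\section{Central values at a fixed level} \label{level-sec}

Let $\mathrm C(M)$ denote the assertion of Theorem C for the integer $M$. It does not refer to any prime $p$, and this is what allows us to change $p$.

\subsection{Level one}

The following result is due to Jin (\cite[Theorem 1]{Jin}). It has a short proof in our setting.

\begin{proposition} \label{level-one-prop}
If $g$ has level $1$ and $\varepsilon(g)=+1$, then $L(g,k/2)\neq0$.
\end{proposition}

\begin{proof} Take $N=1$, $p=2$ and $e=-7$. Modulo the maximal ideal of $\bar\Z_2$ one has $a_\ell(g)\equiv0$ for all odd primes $\ell$ (\cite{Hatada}). Hence
\[ \lambda_g(\mathbf F)\equiv\sum_{n\text{ odd}}q^{n^2}\equiv q\prod_{n\geq1}(1-q^n)^{24}\equiv1/j, \]
where $j$ is the modular invariant. The only Heegner point of discriminant $-7$ has $j=-3375$, which is odd. So $\lambda_g\bigl(\cL(1,-7)\bigr)$ is a unit, and Corollary \ref{transfer-coro}, (1) applies. \end{proof}

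\subsection{Proof of Theorem C}

\begin{proposition} \label{step-prop}
If $\mathrm C(N)$ holds, then $I$ is large and $\mathrm C(Np^r)$ holds for every $r$.
\end{proposition}

\begin{proof} Suppose that $I$ is not large. By Proposition \ref{large-prop}, (3), the number of $g\in Z_k(I,N)$ with $\varepsilon(g)=+1$ is unbounded. Only boundedly many of them lie in $Z_k(J,N)$, by Lemma \ref{J-lemma} and Proposition \ref{large-prop}, (1). The others have $L(g,k/2)=0$ by Corollary \ref{transfer-coro}, (2), which contradicts $\mathrm C(N)$.

So $I$ is large, and $\#Z_k(I,Np^r)$ is bounded in $k$. By Corollary \ref{transfer-coro}, (1), this set contains all the forms counted in $\mathrm C(Np^r)$. \end{proof}

Theorem C follows from Propositions \ref{level-one-prop} and \ref{step-prop} by induction on the number of primes dividing $M$. Applying Proposition \ref{step-prop} once more, we obtain

\begin{corollary} \label{bounded-coro}
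For all $N$, all $p\nmid N$ and all $r$, the number $\#Z_k(I,Np^r)$ is bounded in $k$.
\end{corollary}

\section{Analytic and algebraic ranks in Coleman families}

From now on $N\geq5$, $p\nmid2N$ and $\f$ is as in the introduction.

\subsection{The ideal $I$ on the eigencurve}

\begin{proposition} \label{generic-prop}
One has $\lambda_{f_k}(I)\neq0$ for all but finitely many classical $k\in U$.
\end{proposition}

\begin{proof} Let $\mathcal C$ be the reduced irreducible component of the eigencurve of tame level $N$ that contains $\f$, and let $\mathscr W$ be the component of weight space below it. The tame character is trivial on $\mathcal C$. It is enough to consider the weights in one class $k_1$ modulo $2(p-1)$. As $p$ is odd, there is a character $\nu:\Z_p^\times\to\cO(\mathscr W)^\times$ that specializes to $n\mapsto n^{1-k/2}$ at every such weight $k$.

Let $\Sigma\subset\mathcal C$ be the set of classical cuspidal points with weight in this class. It is Zariski dense. The closure $\mathcal A$ of $\Z_p[\nu(n)T_n:(n,Np)=1]$ in $\cO(\mathcal C)$ is compact (\cite[Lemma 7.2.11]{BC}). So evaluation identifies $\mathcal A$ with the image of $\T$ in $\prod_\Sigma\bar\Z_p$. In other words, for each $t\in\T$ the function $g\mapsto\lambda_g(t)$ on $\Sigma$ extends to an analytic function on $\mathcal C$.

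The integers in $U$ lie in a closed subdisc. Therefore, if the proposition fails in our class, then $I$ vanishes on all of $\mathcal C$. Each newform gives boundedly many points of $\mathcal C$. By Corollary \ref{bounded-coro}, the number of points of $\Sigma$ of weight $k$ is then bounded in $k$. The same holds for classical Eisenstein points.

The component $\mathcal C$ is finite over, and surjects onto, the zero locus of an irreducible Fredholm series $P(\kappa,X)$ over $\mathscr W$, where $X$ is the inverse of the $U_p$-eigenvalue (\cite{CM}, \cite[\S4]{Conrad}). Suppose that $P$ is not a polynomial in $X$, and let $R\geq1$. There is an integer $k_2$ in our class such that $P(k_2,X)$ has at least $R$ zeros, say of slope at most $h$. Over a small disc around $k_2$, the factor of $P$ of slope at most $h$ is a square-free polynomial of degree at least $R$. So it has at least $R$ distinct roots at all but finitely many weights in the disc. For $k>h+1$ the corresponding points of $\mathcal C$ are classical (\cite{Coleman}). For large $R$ this contradicts the bound above.

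Hence $P$ is a polynomial, and $\mathcal C$ has finite degree over $\mathscr W$. By the main theorem of \cite{HN}, a component of finite degree is finite over weight space. By \cite[\S1]{DY}, as a corollary of the halo theorem, a component that is finite over weight space is ordinary. This is impossible, since $\f$ has positive slope. \end{proof}

\subsection{Proof of Theorem B}

The slope is bounded on the integers in $U$, whereas a CM form of level $N$ has slope $0$, $(k-1)/2$ or $k-1$. Discarding finitely many weights, we may thus assume that $k\geq4$, that $g:=f_k$ is not CM and that $\lambda_g\bigl(\cL(1,e)\bigr)\neq0$ for some $e$.

If $\varepsilon(g)=+1$, then $L(g,k/2)\neq0$ by Corollary \ref{transfer-coro}, (1). By Kato's theorem (\cite[Theorem 14.2]{Kato}), this implies that $\Sel(g)$ is finite. This proves (1), and also (2) for this sign.

Suppose that $\varepsilon(g)=-1$ and put $K:=\Q(\sqrt e)$. Consider the $p$-adic modular function
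\[ F_g^{(p)}:=\sum_{p\nmid n}n^{-k/2}a_n(g)q^n \]
of level $N$. The function $\lambda_g(\mathbf F)$ is a linear combination of pullbacks of $F_g^{(p)}$ under degeneracy maps. As in the proof of Lemma \ref{log-lemma}, it follows that $\lambda_g\bigl(\cL(1,e)\bigr)$ is a multiple of $\sum_\sigma F_g^{(p)}(x_N^\sigma)$. So this sum is not zero. By the formula of Bertolini--Darmon--Prasanna (\cite[Theorem 5.13]{BDP}, and \cite[\S4.1]{BDP2} for classical Heegner cycles), the sum is a multiple of the Bloch--Kato logarithm of the Heegner class $y_K\in H^1_f(K,V_g)$, evaluated at the differential of $g$. Thus $y_K\neq0$.

By Nekov\'a\v{r}'s theorem (\cite[Theorem 13.1]{Nek}, completed in \cite[\S II.6.5]{Nek2}), a non-zero Heegner class spans $H^1_f(K,V_g)$. Complex conjugation acts on $y_K$ by $-\varepsilon(g)=1$ (\cite[Proposition 6.2]{Nek}). Therefore $H^1_f(\Q,V_g)$ is the line spanned by the corestriction of $y_K$, which is the class of a cycle defined over $\Q$. This proves (2).\hfill\qedsymbol

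\section{Shafarevich--Tate groups in Coleman families}

In this section $k$ is a classical weight that is congruent to $k_0$ modulo $2(p-1)$ and $p$-adically close to $k_0$. For such weights $\varepsilon(f_k)=\varepsilon(f)$ (see \cite[\S4.1]{PPV}). The word ``bounded'' means bounded independently of $k$.

\subsection{A control lemma}

After shrinking $U$, the family carries a Galois representation $\mathbf T$ that is free of rank $2$ over $R:=\cO[[w]]$ (\cite[Theorem 4.6.6]{LZ}, \cite[\S3.2]{PPV}). We take its self-dual twist. We normalize $w$ so that the weight $k$ corresponds to $w_k=(k-k_0)/p^a$ for a fixed $a$. The specialization $T_k$ of $\mathbf T$ is a lattice in $V_k:=V_{f_k}$, and we use it to define $\Sel(f_k)$. Since $V_f$ is irreducible, any other choice of lattices changes our groups by bounded amounts. Put $A_k:=V_k/T_k$.

As our stabilization is noble, the $(\varphi,\Gamma)$-module of $\mathbf T$ has a triangulation near $k_0$ that specializes to the one given by the chosen refinement of each $f_k$ (\cite[\S6.4]{KPX}). At these points, $H^1$ of its rank one submodule is the line $H^1_f(\Q_p,V_k)$, while $H^0$ and $H^2$ vanish (\cite[\S3]{Pottharst}; see also \cite[\S6.4]{JLZ}). After shrinking $U$ again and multiplying a generator by a power of $p$, we get a class $z\in H^1(\Q_p,\mathbf T)$ whose specialization $z_k$ spans $H^1_f(\Q_p,V_k)$ for all our $k$, including $k_0$.

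Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$. Using restriction and $z$, define
\[ C:=\mathrm{Cone}\Bigl(R\Gamma(G_S,\mathbf T)\oplus R[-1]\longrightarrow R\Gamma(\Q_p,\mathbf T)\Bigr)[-1]. \]
This is a perfect complex over $R$, and its formation commutes with derived specialization. Write $C_k$ for its specialization at $w_k$.

\begin{lemma} \label{control-lemma}
\begin{enumerate}
\item The cohomology of $C_k\otimes L$ lies in degrees $1$ and $2$, and both groups have dimension $r_{\Sel}(f_k)$.
\item The group $H^1(C_k\otimes^{\mathbf L}L/\cO)$ surjects, with bounded kernel, onto a group that contains $\Sel(f_k)$ with bounded index.
\end{enumerate}
\end{lemma}

\begin{proof} By purity, $H^0(\Q_v,V_k)=0$ for all $v\,|\,Np$. By duality and the local Euler characteristic formula, $H^2(\Q_v,V_k)=0$ for these $v$ and $H^1(\Q_v,V_k)=0$ for $v\,|\,N$. Hence $H^1(C_k\otimes L)=H^1_f(\Q,V_k)$, and there is no cohomology outside degrees $1$ and $2$. The Euler characteristic is $-1-1+2=0$. This proves (1).

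For every $n$ we have $A_k[p^n]\simeq A_{k_0}[p^n]$ once $k$ is close to $k_0$. Since $H^0(\Q_v,A_{k_0})$ is finite for $v\,|\,Np$, the groups $H^0(\Q_v,A_k)$ are bounded. For $v\,|\,N$, so are their duals $H^2(\Q_v,T_k)\simeq H^1(\Q_v,A_k)$. Therefore $\Sel(f_k)$ has bounded index in the group $\Sel'$ of classes in $H^1(G_S,A_k)$ that satisfy the Bloch--Kato condition at $p$.

The map $L/\cO\to H^1(\Q_p,A_k)$ given by $z_k$ has image $H^1_f(\Q_p,A_k)$. Its kernel is bounded, because $z_{k_0}$ is not torsion and $z_k\equiv z_{k_0}\pmod{p^n}$ for $k$ close to $k_0$. The exact sequence
\[ H^0(\Q_p,A_k)\longrightarrow H^1(C_k\otimes^{\mathbf L}L/\cO)\longrightarrow H^1(G_S,A_k)\oplus L/\cO\longrightarrow H^1(\Q_p,A_k) \]
now shows that its second term surjects onto $\Sel'$ with bounded kernel. \end{proof}

\subsection{Proof of Theorem A}

Put $r:=r_{\Sel}(f)$. By Theorem B, if $k\neq k_0$ is close enough to $k_0$, then $\Sha(f_k)$ is finite and $r_{\Sel}(f_k)=r_{\min}(f)$.

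The localization $R_{(w)}$ is a discrete valuation ring with residue field $L$. By Lemma \ref{control-lemma}, (1) at $k_0$, the complex $C\otimes R_{(w)}$ is homotopy equivalent to the localization of
\[ C':=\Bigl[R^r\xrightarrow{\ \mathrm{diag}(w^{n_1},\dots,w^{n_t},0,\dots,0)\ }R^r\Bigr], \]
placed in degrees $1$ and $2$, where $t\leq r$ and all $n_i\geq1$. Clearing denominators, we get maps $C\to C'$ and $C'\to C$ whose composites are homotopic to multiplication by some $u\in R$ with $u(0)\neq0$. The valuation of $u(w_k)$ is bounded. Specializing at $k\neq k_0$ and tensoring with $L$, we find that $r-t=r_{\Sel}(f_k)=r_{\min}(f)$.

Now specialize and tensor with $L/\cO$. We get maps in both directions between the groups $H^1(C_k\otimes^{\mathbf L}L/\cO)$ and
\[ (L/\cO)^{r-t}\oplus\bigoplus_{i=1}^t\cO/w_k^{n_i}\cO \]
whose composites are multiplication by $u(w_k)$. The same is then true of the quotients by the maximal divisible subgroups, and these quotients have boundedly many generators. By Lemma \ref{control-lemma}, (2), the lengths of the cyclic factors of $\Sha_\BK(f_k)$ differ by bounded amounts from those of $\bigoplus_i\cO/(k-k_0)^{n_i}\cO$.

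The lattice $T_k$ has a perfect alternating pairing with values in $\cO(1)$. By Flach's theorem (\cite{Flach}), the group $\Sha_\BK(f_k)$ then has a perfect skew-symmetric pairing. As $p$ is odd, its cyclic factors occur in pairs. Letting $k\to k_0$, we see that each value occurs an even number of times among the $n_i$. So $t=2s$, and the $n_i$ can be listed as $e_1,e_1,\dots,e_s,e_s$. This gives the required homomorphism. Finally, $s=0$ if and only if $r\leq1$.\hfill\qedsymbol

\subsection{Elliptic curves}

Let $E/\Q$ be a non-CM elliptic curve of conductor $N$, with newform $f$, and let $p\nmid2N$. The Hecke polynomial at $p$ has distinct roots. If $E$ is ordinary at $p$, then its Tate module is not split at $p$ (\cite[Chapter IV, \S A.2.4]{Serre-abelian}). Hence $f$ always has a noble $p$-stabilization of positive slope.

\begin{corollary} \label{elliptic-coro}
\begin{enumerate}
\item The groups $\Sha_\BK(f_k)$ stay bounded as $k\to2$ if and only if the $p^\infty$-Selmer group of $E$ has corank at most $1$.
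\item Let $p\neq389$ be an odd prime and let $n\geq1$. There are infinitely many newforms $g$ of level $389$ and analytic rank $0$ whose $p$-primary Shafarevich--Tate group is finite and contains $(\Z/p^n\Z)^2$.
\end{enumerate}
\end{corollary}

\begin{proof} Part (1) is a special case of Theorem A. For (2), apply Theorems A and B to the elliptic curve $y^2+y=x^3+x^2-2x$, which has conductor $389$, root number $+1$ and rank $2$. \end{proof}

\end{document}
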